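\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Sobolev regularity of a Boltzmann solution]{Optimal Sobolev regularity of a Boltzmann solution between convex and concave walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hard sphere Boltzmann equation with specular reflection in a uniformly convex container from which any finite number of disjoint convex obstacles has been removed. For Gevrey walls and H\"older data, we prove that the solution belongs to $H^s$ for every $s<\frac12$, for as long as it has a Gaussian upper bound. The exponent depends neither on the number of obstacles nor on time, and it cannot be raised. If convex and concave parts may alternate on a single wall, no positive exponent is possible: we construct a Gevrey domain in which the solution with generic smooth data belongs to no Sobolev space of positive order.
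\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and main results}
The density $F(t,x,v)\ge0$ of a rarefied gas of hard spheres in a vessel $\Om$ solves
\begin{equation}\label{B}
\p_tF+v\cdot\nabla_xF=Q^+(F,F)-\nu(F)F,\qquad F|_{t=0}=F_0,
\end{equation}
where
\[
Q^+(F,G)=\int_{\R^3}\int_{\mathbb S^2}|(v-u)\cdot\omega|F(u')G(v')\,d\omega\,du,\qquad \nu(F)=2\pi\int_{\R^3}|v-u|F(u)\,du,
\]
and $v'-v=u-u'=((u-v)\cdot\omega)\omega$. On $\p\Om$, with unit normal $n$, we impose specular reflection:
\[
F(t,x,v)=F(t,x,v-2(n\cdot v)n).
\]

The well-posedness theory for this problem is set in $L^\infty$ \cite{Guo,KL18}, whereas the convergence theorem of Desvillettes and Villani \cite{DV} assumes Sobolev bounds of all orders. How much regularity a solution really has depends on the shape of the wall. In uniformly convex domains, Guo, Kim, Tonon and Trescases \cite{GKTT17} proved weighted $C^1$ estimates. For \emph{diffuse} reflection the non-convex case is also understood. Discontinuities form \cite{Kim}, but BV regularity persists in every $C^2$ domain \cite{GKTT16}.

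Much less is known for specular reflection in non-convex domains. Outside one uniformly convex body, Kim and Lee \cite{KL24} proved $C^{0,\frac12-}$ regularity, and An and Lee \cite{AL25} reached the exponent $\frac12$. There each trajectory bounces at most once. In \cite{AL23}, An and Lee combined a convex wall with a concave one. Between two concentric cylinders they obtained a weighted, local in time $C^{0,\frac14-}$ estimate from explicit formulas for the trajectories, and they pointed to general mixed geometries as a much harder problem.

The difficulty is that a grazing bounce can replace the distance between two trajectories by its square root. With several obstacles this can happen repeatedly, and the billiard is in general chaotic. We show that half a derivative in $L^2$ survives all the same, provided the convex and concave parts lie on different walls.

\begin{definition}[container with obstacles]\label{dom}
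Let $m\in\{2,3\}$ and $J\ge0$. Let $\xi_0,\dots,\xi_J:\R^m\to\R$ be convex functions, each negative somewhere, with $\nabla^2\xi_0\ge cI$ for some $c>0$. Assume that they are Gevrey: for some $\kappa\ge1$, $|\p^\beta\xi_j|\le C^{|\beta|+1}(|\beta|!)^\kappa$ on each compact set. Assume that the sets $O_j=\{\xi_j\le0\}$ are compact, and that $O_1,\dots,O_J$ are disjoint and lie in the interior of $O_0$. Put
\[
D=\{\xi_0<0,\ \xi_1>0,\dots,\ \xi_J>0\}.
\]
We take $\Om=D$ if $m=3$, and $\Om=D\times\mathbb T$ if $m=2$.
\end{definition}

Analytic walls are the case $\kappa=1$. The obstacles may have flat parts, and no symmetry is assumed.

Write $z=(x,v)$, and let $\Phi_t=(X_t,V_t)$ be the billiard flow. In any smooth bounded domain or periodic cylinder it is defined almost everywhere and preserves Lebesgue measure \cite[Chapter 6]{CFS}. It preserves $|v|$, and $\Phi_{-t}=\iota\Phi_t\iota$ with $\iota(x,v)=(x,-v)$. A \emph{mild solution} on $[0,T]$ is a measurable $F\ge0$ such that, for every $t$ and almost every $z$,
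\begin{equation}\label{mild}
F(t,z)=e^{-I(0)}F_0(\Phi_{-t}z)+\int_0^te^{-I(\tau)}Q^+(F,F)(\tau,\Phi_{\tau-t}z)\,d\tau,
\end{equation}
where $I(\tau)=\int_\tau^t\nu(F)(\sigma,\Phi_{\sigma-t}z)\,d\sigma$. Data of any size with a Gaussian bound have a local mild solution with a Gaussian bound; see \cite{GKTT17} and Section \ref{sec:neg}. For $0<s<1$, $W^{s,p}$ is the Gagliardo space, and $H^s=W^{s,2}$.

\begin{theorem}\label{main}
Let $\Om$ be as in Definition \ref{dom}, and let $T,M,\vartheta>0$ be arbitrary. Let $F$ be a mild solution on $[0,T]$ with
\[
F\le Me^{-\vartheta|v|^2},\qquad |F_0(z)-F_0(\bar z)|\le M|z-\bar z|^{1/2}\quad\text{for all }z,\bar z .
\]
For every $0<s<\frac12$ there are $c,C>0$, depending only on $\Om,T,M,\vartheta,s$, such that
\begin{equation}\label{est}
\sup_{0\le t\le T}\big\|e^{c|v|^2}\big(F(t,z+h)-F(t,z)\big)\big\|_{L^2}\le C|h|^s,\qquad h\in\R^6,\ |h|\le1.
\end{equation}
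The norm is taken over all $z$ with $z,z+h\in\Om\times\R^3$. Consequently
\[
F\in L^\infty\big(0,T;W^{s,p}(\Om\times\R^3)\big)\qquad\text{whenever } 2\le p<\infty,\ 0<sp<1.
\]
\end{theorem}

To state the converse results, let $k\in\mathbb N\cup\{\infty\}$. Take the closure of $C_c^\infty(\Om\times\R^3)$ for the norms $\|e^{2|v|^2}\p^\beta F_0\|_\infty$, $|\beta|\le k$. Let $\mathcal X_k$ be the set of its nonnegative elements with $\|e^{2|v|^2}F_0\|_\infty<\eps_0$, where $\eps_0$ is a small constant for which the solution exists on $[0,1]$. This is a Baire space, and \emph{generic} means outside a meagre set. These data vanish on $\p\Om$ to order $k$, so the results below do not come from a failure of compatibility conditions.

\begin{theorem}\label{sharp}
Let $1<p<\infty$, $1/p<s<1$ and $k\in\mathbb N$. There is a disc with finitely many disjoint discs removed, $D\subset\R^2$, with the following property. In $\Om=D\times\mathbb T$, for each $t\in(0,1]$ and generic $F_0\in\mathcal X_k$, we have $F(t)\notin W^{s,p}(\Om\times\R^3)$.
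\end{theorem}

\begin{theorem}\label{loss}
There is a bounded domain $\Om\subset\R^3$ with Gevrey boundary, diffeomorphic to a ball, with the following property. For each $t\in(0,1]$ and generic $F_0\in\mathcal X_\infty$,
\[
F(t)\notin W^{s,p}(\Om\times\R^3)\qquad\text{for all } s>0,\ 1\le p\le\infty .
\]
\end{theorem}

\begin{remark}
By Theorem \ref{sharp}, the threshold $sp=1$ in Theorem \ref{main} is optimal for the class of Definition \ref{dom}, even when all walls are circular cylinders. By Theorem \ref{loss}, the geometric hypothesis cannot be dropped. Since $BV\subset W^{s,1}$ for $s<1$, it also shows that the BV theorem of \cite{GKTT16} is false for specular reflection.
\end{remark}

\begin{remark}
Estimate \eqref{est} has no weight vanishing at grazing or at small velocities. It is an integral estimate, so it does not contain the pointwise bounds of \cite{KL24,AL23,AL25} in the special geometries of those papers. We do not treat the endpoint $sp=1$, the optimal exponent for $p<2$, or walls that are only $C^\infty$.
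\end{remark}

\subsection{Preliminaries}
We write $\langle v\rangle=(1+|v|^2)^{1/2}$ and $\hat v=v/|v|$. Constants implicit in $\lesssim$ and $\approx$ may depend on the fixed data of the statement being proved. They never depend on the parameters $R,\delta,h,\rho$ below.

Estimate \eqref{Qv} in the next lemma is a pointwise form of the smoothing property of $Q^+$ discovered by Lions \cite{Lions}.

\begin{lemma}\label{coll}
Let $|F|,|\bar F|\le Me^{-\vartheta|v|^2}$ be functions of $v$. Let $w=e^{\gamma|v|^2}$ with $0<\gamma_0\le\gamma\le\vartheta/2$. Then $|Q^+(F,F)|\lesssim\langle v\rangle e^{-\vartheta|v|^2}$ and, for $|v-\bar v|\le1$,
\begin{align}
w|Q^+(F,F)-Q^+(\bar F,\bar F)|+\langle v\rangle^{-1}|\nu(F)-\nu(\bar F)|&\lesssim\|w(F-\bar F)\|_{L^2_v},\label{Qx}\\
|Q^+(F,F)(v)-Q^+(F,F)(\bar v)|+|\nu(F)(v)-\nu(F)(\bar v)|&\lesssim\langle v\rangle|v-\bar v|^{1/2}.\label{Qv}
\end{align}
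\end{lemma}
\begin{proof}
The first bound follows from conservation of energy, and the bounds on $\nu$ are immediate. Carleman's representation reads
\begin{equation}\label{carl}
Q^+(F,G)(v)=2\int_{\R^3}\frac{G(v+a)}{|a|}\int_{b\perp a}F(v+b)\,db\,da,
\end{equation}
and it is symmetric in $F$ and $G$. For $a\perp b$ we have $w(v)=w(v+a)w(v+b)/w(v+a+b)$, and
\[
\frac{w(v+b)|F(v+b)|}{w(v+a+b)}\lesssim e^{-c|v+b|^2-c|a|^2}.
\]
Hence $w|Q^+(F,G)|\lesssim\int|a|^{-1}e^{-c|a|^2}|wG|(v+a)\,da\lesssim\|wG\|_{L^2}$. This gives \eqref{Qx}.

By \eqref{Qx} and mollification, it suffices to prove \eqref{Qv} for continuous $F$. Push the measure $F(v+a)F(v+b)\,da\,db$ forward by $(a,b)\mapsto a\cdot b$. The image has a continuous density, whose value at $0$ is $\frac12Q^+(F,F)(v)$. Its Fourier transform is
\[
\mathcal I(k,v)=\iint F(u)F(u')e^{ik(u-v)\cdot(u'-v)}\,du\,du'.
\]
Plancherel's theorem in $u$ gives $|\mathcal I|\lesssim\min(1,|k|^{-3/2})$ and $|\nabla_v\mathcal I|\lesssim\langle v\rangle|k|^{-1/2}$. Thus $Q^+(F,F)(v)=\pi^{-1}\int\mathcal I(k,v)\,dk$, and the difference in \eqref{Qv} is at most a constant times
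\[
\langle v\rangle\int_\R|k|^{-3/2}\min(1,|k||v-\bar v|)\,dk\lesssim\langle v\rangle|v-\bar v|^{1/2}.\qedhere
\]
\end{proof}

We also use effective quantifier elimination, in the following form.

\begin{lemma}[\cite{Ren}; {\cite[Theorem 14.16]{BPR}}]\label{QE}
Let $\mathcal P(a,y,\sigma)$ be a Boolean combination of sign conditions on at most $n\ge2$ real polynomials of degree at most $d\ge2$ in $(a,y,\sigma)\in\R\times\R^k\times\R$, $k\ge1$. Then
\[
\{a\in\R:\ \exists y\ \forall\sigma\ \ \mathcal P(a,y,\sigma)\}
\]
is a union of at most $(nd)^{Ck}$ intervals, possibly reduced to points. The constant $C$ is absolute.
\end{lemma}
Indeed, the cited theorems describe this set by sign conditions on $(nd)^{O(k)}$ polynomials in $a$ of degree $d^{O(k)}$.

\subsection{Scheme of proof and organization of the paper}
By \eqref{Qv}, the collision terms have half a derivative in $v$ as soon as $F$ is bounded by a Gaussian. So only their regularity in $x$ has to be propagated, and only $DX_t$ enters the iteration. Since the flow is symplectic, $DX_t$ is controlled by the velocity derivative of the reversed flow. After the change of variables $y=X_t(z)$, we are left with
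\[
\sup_y\int|\p_v\Phi_{-t}(y,v)|\,dv,
\]
which measures the length of curves on the wave front emitted from $y$. For geodesic flows, the growth of such fronts is the subject of Ma\~n\'e's formula \cite{Mane}.

We bound these lengths by counting intersections, not by multiplying the singular derivatives of successive bounces. Following an idea of Yomdin \cite{Yom}, we replace the walls by algebraic ones. Trajectories within $\delta$ of grazing are discarded, and $N$ bounces then cost a factor of about $(N\log\frac1\delta)^{CN}$. An adiabatic invariant of Lazutkin type \cite{Laz} gives $N\lesssim(1+|v|t)^{3/2}$, except for trajectories which glide along the container. As $\frac32<2$, Gaussian weights absorb this cost. Gliding trajectories and short flights are treated directly, so that the iteration loses no logarithm on short time intervals.

Section 2 contains the geometric estimates and Section 3 the counting argument. Section 4 converts them into difference estimates. Theorem \ref{main} is proved in Section 5, and Theorems \ref{sharp} and \ref{loss} in Section 6.

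\section{Trajectory analysis}
In Sections 2 and 3 we consider the billiard in $D\subset\R^m$. Fix $R\ge2$ and $t\in[0,T]$. Speeds are at most $2R$, so trajectories on $[0,t]$ have length at most
\[
\ell=2Rt.
\]
A \emph{flight} is a straight piece of a trajectory between bounces or endpoints. Call $z$ \emph{regular} if its trajectory starts and ends in the open set $D$ and meets the walls finitely often, always transversally. Near a regular point $\Phi_t$ is smooth and symplectic, so
\[
D\Phi_{-t}(\Phi_tz)=\begin{pmatrix}(\p_vV_t)^T&-(\p_vX_t)^T\\-(\p_xV_t)^T&(\p_xX_t)^T\end{pmatrix}(z).
\]
The second column gives
\begin{equation}\label{dual}
|DX_t(z)|\lesssim|\p_v\Phi_{-t}(\Phi_tz)|.
\end{equation}

We use a version of the kinetic distance of \cite{Guo,GKTT17}:
\[
\alpha(x,v)^2=-\xi_0(x)+(\hat v\cdot\nabla\xi_0(x))^2 .
\]
It is unchanged by a bounce on $\p O_0$. The function $\varphi(\tau)=\xi_0(x+\tau\hat v)$ has $\varphi''\approx1$ in $O_0$, so $\varphi'^2\approx\varphi-\min\varphi$ and $\alpha^2\approx-\min\varphi$. Hence $\alpha$ is comparable to the length $\lambda$ of the chord of $O_0$ through $x$ in the direction $v$. It is also comparable to the angle $\theta$ between this chord and $\p O_0$ at either end.

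\begin{lemma}\label{adia}
Any two states $z,z'$ on a trajectory of length at most $\ell$ satisfy
\begin{equation}\label{ad}
\alpha(z')^{-2}\le C_0\big(\alpha(z)^{-2}+1+\ell\big).
\end{equation}
Moreover, put $a_\ell=c_0(1+\ell)^{-1/2}$ with $c_0>0$ small.
\begin{enumerate}
\item[(i)] If $\alpha(z)\le2a_\ell$, then $\alpha\approx\alpha(z)$ along the trajectory, which stays in a thin collar of $\p O_0$ and meets no obstacle.
\item[(ii)] If $\alpha(z)\ge a_\ell/2$, then $\alpha\gtrsim a_\ell$ along the trajectory, which has at most $N=\lceil C(1+\ell)^{3/2}\rceil$ bounces.
\end{enumerate}
\end{lemma}
\begin{proof}
At a bounce on $\p O_0$ with small angle $\theta$ and unit direction $\omega$, put
\[
\mathcal J=\frac{\sin^3\theta}{\mathrm{II}(\omega_{\rm tan},\omega_{\rm tan})}\approx\theta^3,
\]
where $\mathrm{II}$ is the second fundamental form. The value is the same for the incoming and outgoing directions.

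Let $\mathsf d$ be the signed distance to $\p O_0$, negative inside. On the wall, $\nabla^2\mathsf d(\omega,\omega)=\mathrm{II}(\omega_{\rm tan},\omega_{\rm tan})$. Parametrize a short chord by arc length $\tau\in[-\lambda/2,\lambda/2]$ and write $\mathsf d=(\tau^2-\lambda^2/4)\psi(\tau)$. The function $\psi$ is a second divided difference of $\mathsf d$. Thus $\psi\approx1$, and its derivatives are bounded uniformly in the chord. At the ends $\tau=\pm\lambda/2$,
\begin{equation}\label{ends}
\sin\theta_\pm=\lambda\psi,\qquad \mathrm{II}(\omega_{\rm tan},\omega_{\rm tan})=2\psi+4\tau\psi'.
\end{equation}
Therefore $\log\mathcal J_\pm=\log(\lambda^3/2)+H(\pm\lambda/2)$, where
\[
H(\tau)=3\log\psi-\log(\psi+2\tau\psi').
\]
Since $H'(0)=0$, we have $H(\lambda/2)-H(-\lambda/2)=O(\lambda^3)$. It follows that $|\mathcal J_+^{-2/3}-\mathcal J_-^{-2/3}|\lesssim\lambda$.

By reversibility we may assume that $z$ precedes $z'$. Sum the last inequality over consecutive short chords. Start either at $z$ or at the last flight before $z'$ on which $\alpha$ exceeds a fixed small constant. Every flight meeting an obstacle is of the latter kind, because $\alpha^2\ge-\xi_0$. This proves \eqref{ad}.

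Using \eqref{ad} in both directions gives (i) and the first part of (ii). Two consecutive bounces cannot lie on the same obstacle, and different walls are a positive distance apart. So in case (ii) every complete flight has length $\gtrsim a_\ell$.
\end{proof}

Bounds of the next type are due to \cite{GKTT17}. We include a short proof.

\begin{lemma}\label{gal}
If $\alpha=\alpha(z)\le2a_\ell$ and $x,X_t(z)\in D$, then $z$ is regular and
\[
|D\Phi_t(z)|\lesssim e^{C\ell}\,\frac{R+|v|^{-1}}{\alpha^2},\qquad |DX_t(z)|\lesssim e^{C\ell}\,\frac{1+|v|^{-1}}{\alpha}.
\]
\end{lemma}
\begin{proof}
Describe a bounce by the point $p\in\p O_0$, the unit tangential direction $e$ and the angle $\theta$. The outgoing direction is $\omega=e\cos\theta-n(p)\sin\theta$, with $n$ the outward normal. The chord length $\lambda$ solves
\[
\omega\cdot\nabla\xi_0(p)+\lambda\int_0^1(1-\tau)\nabla^2\xi_0(p+\tau\lambda\omega)(\omega,\omega)\,d\tau=0.
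\]
Hence $\lambda$ and the next bounce $(p',e',\theta')$ are smooth in $(p,e,\theta)$ up to $\theta=0$. At $\theta=0$ we have $\lambda=0$ and $(p',e')=(p,e)$. By \eqref{ends}, $\theta'=\theta+O(\theta^2)$.

So $\lambda$ and the increments of $(p,e,\log\theta)$ all have the form $\theta$ times a smooth function of $(p,e,\theta)$. Their differentials in the variables $(p,e,\log\theta)$ are $O(\theta)$. Since $\sum\theta_i\lesssim1+\ell$, the last bounce and the length travelled up to it have differentials $O(e^{C\ell})$ with respect to the first bounce.

Let $\lambda_0\lesssim\alpha$ be the length of the first flight. Then $\p_x\lambda_0=O(1/\alpha)$ and $\p_{\hat v}\lambda_0=O(\lambda_0/\alpha)=O(1)$. For the first bounce, $(\lambda_0,p,e,\log\theta)$ therefore has $x$-derivative $O(\alpha^{-2})$ and $\hat v$-derivative $O(\alpha^{-1})$. After $n$ bounces,
\[
X_t=p_n+\Big(|v|t-\sum_{i<n}\lambda_i\Big)\omega_n,\qquad V_t=|v|\omega_n .
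\]
This proves the first bound, and also $|\p_v\Phi_t|\lesssim e^{C\ell}(1+|v|^{-1})/\alpha$. The same argument applies to the reversed trajectory, so \eqref{dual} gives the second bound.
\end{proof}

\begin{lemma}\label{short}
There is $\ell_*\in(0,1]$ such that, if $\ell\le\ell_*$, then for all $y\in D$
\[
\int|\p_v\Phi_t(y,v)|\,dv\lesssim R^m.
\]
The integral is over those $|v|\le2R$ for which $(y,v)$ is regular and $\alpha\ge a_\ell/2$ somewhere on its trajectory.
\end{lemma}
\begin{proof}
By Lemma \ref{adia}, $\alpha\gtrsim1$ on such a trajectory. For small $\ell_*$ it has at most one bounce, and the case of no bounce is trivial.

Suppose it bounces at $p=y+\tau\omega$, where $\omega=\hat v$, and leaves in the direction $\omega'$. Let $n$ be the normal pointing into $D$, let $\mathsf R$ be the reflection, and let $\mathcal K=dn$ be the shape operator. Let $P$ project $\omega^\perp$ along $\omega$ onto the tangent plane. Differentiating $\omega'=\omega-2(\omega\cdot n)n$ gives
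\[
\p_\omega\omega'=\mathsf R(I+\tau\Theta),\qquad \Theta=2|\omega\cdot n|\,P^T\mathcal KP .
\]
Also $\p_\omega X_t=\mathsf R\big(\tau I+(|v|t-\tau)(I+\tau\Theta)\big)$. Hence $|\p_v\Phi_t|\lesssim1+\|I+\tau\Theta\|$. On $\p O_0$ this is bounded, because $|\omega\cdot n|\gtrsim1$.

On an obstacle $O_j$ we have $\Theta\ge0$, so $1\le\|I+\tau\Theta\|\le\det(I+\tau\Theta)$. This is the Jacobian of $\omega\mapsto\omega'$, and it remains to see that this map is injective. The convex function $q\mapsto|q-y|-\omega'\cdot q$ has gradient $\omega-\omega'$ at $p$, which is a negative multiple of $n$. Thus $p$ minimizes it on $O_j$. If two bounce points give the same $\omega'$, then $|q-y|$ is affine between them. They then lie on one ray from $y$, so the directions $\omega$ agree.
\end{proof}

\section{Variation of the billiard flow along lines}
Put $\eta_0=-\xi_0$ and $\eta_j=\xi_j$ for $j\ge1$, and let
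\[
q_j(x,v)=\eta_j(x)+|v\cdot\nabla\eta_j(x)|.
\]
Fix a small $\delta_0$ and let $0<\delta<\delta_0$. A trajectory on $[0,t]$ is \emph{$\delta$-transversal} if, for every $j$, we have $q_j\ge\delta$ along it and $\eta_j\ge\delta$ at both endpoints.

Let $\cS_\delta$ be the set of $z$ with $|v|\le2R$ whose trajectory is $\delta$-transversal and has at most $N$ bounces, with $N$ as in Lemma \ref{adia}. Its points are regular, and $\iota\Phi_t\cS_\delta=\cS_\delta$. Define
\begin{equation}\label{L}
L=\Big(R\log\frac1\delta\Big)^{C(1+\ell)^{3/2}},\qquad
L_0=\begin{cases}C,&\ell\le\ell_*,\\ L,&\ell>\ell_*,\end{cases}
\end{equation}
where $C$ will be enlarged finitely many times.

\begin{lemma}\label{meas}
The set of $z$ with $|v|\le2R$ whose trajectory is not $\delta$-transversal has measure $\lesssim R^{m+1}\delta$.
\end{lemma}
\begin{proof}
Near the $j$-th wall, $q_j(\Phi_\tau z)$ is continuous across bounces and is Lipschitz in $\tau$ with constant $CR^2$. If it is less than $\delta$ at some time, then it is less than $2\delta$ at one of $O(R^2/\delta)$ equally spaced times. The set $\{q_j<2\delta,\ |v|\le2R\}$ has measure $\lesssim\delta^2R^{m-1}$, and the flow preserves measure. The conditions at the endpoints exclude a further set of measure $\lesssim\delta R^m$.
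\end{proof}

\begin{proposition}\label{count}
Let $\mathcal L\subset\R^{2m}$ be any straight line, parametrized by arc length $a$.
\begin{enumerate}
\item[(i)] There is a union $U\subset\mathcal L$ of at most $L$ intervals with $\cS_{2\delta}\cap\mathcal L\subset U\subset\cS_\delta$.
\item[(ii)] $\displaystyle\int_{\cS_{2\delta}\cap\mathcal L}|\p_a\Phi_t|\,da\le L$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: polynomial walls.} Let $\mathcal Q$ be a closed cube containing $O_0$ in its interior. The Chebyshev coefficients of a Gevrey function on $\mathcal Q$ are $O(e^{-c|k|^{1/\kappa}})$, since they are Fourier coefficients of a periodic Gevrey function. Truncating the series and using Markov's inequality, we find polynomials $\tilde\eta_j$ with
\[
\|\eta_j-\tilde\eta_j\|_{C^3(\mathcal Q)}\le\epsilon:=(\delta/R)^{C_1N},\qquad \deg\tilde\eta_j\le d\lesssim(\log1/\epsilon)^\kappa .
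\]
Here $C_1$ is fixed in Step 2. This is the only use of the Gevrey hypothesis. Let $\tilde\Phi$ be the billiard flow in the table $\{x\in\mathcal Q:\tilde\eta_j(x)>0\text{ for all }j\}$.

\emph{Step 2: stability.} Let $\delta'\in\{3\delta/2,2\delta\}$. Suppose the trajectory of $z$ in one of the two tables is $\delta'$-transversal and has at most $N$ bounces. We claim that its trajectory in the other table is $(\delta'-\delta/2)$-transversal, meets the same sequence of walls, and satisfies
\[
|D\Phi_t(z)-D\tilde\Phi_t(z)|\le1.
\]

Consider one flight, and write $\eta_j$ for the functions defining the first table. Wherever $\eta_j<\delta/2$ on this flight, the time derivative of $\eta_j$ has modulus at least $\delta/2$. Each component of $\{\eta_j<\delta/2\}$ is therefore an interval of strict monotonicity which reaches an end of the flight. That end is a bounce on the $j$-th wall, because the walls are separated and $\eta_j\ge\delta$ at times $0$ and $t$.

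Consequently a perturbation of size $(\delta/R)^C$ of the walls and of the starting state creates no new bounce. It only moves the simple zero which ends the flight. Apply the implicit function theorem to this zero. The duration of the flight, the state after the bounce, and their first derivatives in the starting state are bounded by $(R/\delta)^C$. They change by at most $(R/\delta)^C$ times the size of the perturbation.

After at most $N+1$ flights the accumulated errors are at most $(R/\delta)^{CN}\epsilon$. No bounce occurs within time $c\delta/R$ of $t$. The claim follows for $C_1$ large.

\emph{Step 3: counting.} Let $U$ be the set of points of $\mathcal L$ with $|v|\le2R$ whose trajectory in the polynomial table is $\frac32\delta$-transversal and has at most $N$ bounces. Step 2 gives the inclusions in (i).

Fix one of the at most $C^N$ sequences of walls $j_1,\dots,j_n$ with $n\le N$. Let $(x_0,v_0)$ be the point of $\mathcal L$ with parameter $a$. It lies in the corresponding part of $U$ exactly when there exist times $0=t_0<\dots<t_{n+1}=t$, points $x_i$ and velocities $v_i$ with the following properties.
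\begin{itemize}
\item $x_{i+1}=x_i+(t_{i+1}-t_i)v_i$ for $0\le i\le n$, and $|v_0|\le2R$.
\item For $1\le i\le n$, we have $\tilde\eta_{j_i}(x_i)=0$ and $|g_i|^2(v_i-v_{i-1})=-2(v_{i-1}\cdot g_i)g_i$, where $g_i=\nabla\tilde\eta_{j_i}(x_i)$.
\item $\tilde\eta_j\ge\frac32\delta$ at $x_0$ and at $x_{n+1}$, for all $j$.
\item For all $\sigma\in[0,1]$ and all $i,j$, the point $x=(1-\sigma)x_i+\sigma x_{i+1}$ lies in $\mathcal Q$, and $\tilde\eta_j(x)\ge0$, $\tilde q_j(x,v_i)\ge\frac32\delta$.
\end{itemize}
This formula has $O(N)$ existential variables, one universal variable, and $O(N)$ polynomials of degree $O(d)$. By Lemma \ref{QE}, $U$ is a union of at most $(CNd)^{CN}\le L$ intervals. This proves (i).

Add the condition that one coordinate of $\tilde\Phi_t=(x_{n+1},v_n)$ equals a given number $b$. The same bound holds for the resulting level set, uniformly in $b$. For almost every $b$ this level set is discrete, by Sard's theorem, so it has at most $L$ points. The coordinate ranges over an interval of length $O(R)$. The one-dimensional area formula therefore gives $\int_U|\p_a\tilde\Phi_t|\,da\lesssim RL$. Since $U$ has length $O(R)$, Step 2 yields (ii).
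\end{proof}

\section{Difference quotient estimates}
We return to $\Om$. For $h\in\R^6$ with $|h|\le1$, put
\[
r=|h|+\delta,\qquad \Delta\Phi(z)=\Phi_t(z+h)-\Phi_t(z),\qquad \Delta X(z)=X_t(z+h)-X_t(z).
\]
Let $Z_R$ be the set of $z$ with $|v|\le R$ and $z,z+h\in\Om\times\R^3$.

\begin{proposition}\label{diff}
There is a set $\G=\G(t,R,h,\delta)\subset Z_R$ such that
\begin{equation}\label{ab}
|Z_R\setminus\G|+\int_\G|\Delta\Phi|\,dz\le Lr,
\end{equation}
and, for every ball $B$ of radius $\rho$,
\begin{equation}\label{c}
\big|\{z\in\G:\ |\Delta X|>\rho,\ \text{and } X_t(z)\in B\text{ or }X_t(z+h)\in B\}\big|\le L_0R^3\rho^2|h|.
\end{equation}
The same holds for $\Phi_{-t}$.
\end{proposition}
\begin{proof}
We first work in $D\subset\R^m$ and prove \eqref{c} with right side $L_0R^m\rho^{m-1}|h|$. Write $z_a=z+ah$ for $0\le a\le1$.

Discard the points with $\dist(x,\p D)\le C_2|h|(1+|v|^{-1})$. They have measure $\lesssim R^m|h|$, since $m\ge2$. Let $C_2$ be large. For the remaining points, the segment $z_a$ stays over $D$ and the speed changes by a factor at most $2$ along it. So does $\alpha$, because $\alpha^2\gtrsim\dist(x,\p D)$ while $\alpha^2$ changes by $O(|h|(1+|v|^{-1}))$.

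\emph{Case 1: $\alpha(z)\le a_\ell$.} Put $(y,u)=\Phi_tz$ and $K=Ce^{C\ell}(1+|u|^{-1})$. By Lemmas \ref{adia} and \ref{gal}, $|DX_t(z_a)|\le K/\alpha(y,u)$ whenever $X_t(z_a)\in D$. Include $z$ in $\G$ if
\[
\dist(y,\p D)>K|h|/\alpha(y,u).
\]
By continuity, $X_t(z_a)$ then never reaches the wall. So $\Phi_t$ is smooth along the segment, and $|\Delta X|\le K|h|/\alpha(y,u)$.

Here $y$ lies in a collar of $\p O_0$, where $|\nabla\xi_0|\gtrsim1$. For such $y$ and any $b>0$,
\begin{equation}\label{ang}
|\{\hat u\in\mathbb S^{m-1}:\alpha(y,u)\le b\}|\lesssim b .
\end{equation}
Change variables from $z$ to $(y,u)$. By \eqref{ang}, the points of Case 1 outside $\G$ have measure at most a constant times
\[
\int_{|u|\le R}\int_D\min\Big(1,\frac{K|h|}{\dist(y,\p D)}\Big)dy\,du\lesssim e^{C\ell}R^m|h|\log\Big(2+\frac1{|h|}\Big)\le Lr .
\]
The integral in \eqref{ab} is bounded by Lemma \ref{gal}, since $\int\alpha^{-2}d\hat v\lesssim\dist(x,\p O_0)^{-1/2}$ is integrable in $x$.

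If $|\Delta X|>\rho$, then $\alpha\lesssim K|h|/\rho$ at both $\Phi_tz$ and $\Phi_t(z+h)$. By \eqref{ang} and invariance of measure, the contribution to \eqref{c} is $\lesssim e^{C\ell}R^m|B||h|/\rho$.

\emph{Case 2: $\alpha(z)>a_\ell$.} All the points $z_a$ have at most $N$ bounces. Include $z$ in $\G$ if the whole segment lies in $\cS_\delta$.

Suppose $z$ is not included. Either $z\notin\cS_{2\delta}$, and Lemma \ref{meas} applies, or $z$ lies in the set $U$ of Proposition \ref{count} for the line $z+\R h$. In the second case the segment leaves $U$, so $z$ is within $|h|$ of an endpoint of one of its intervals. Fubini's theorem over the lines parallel to $h$ bounds the measure of these points by $Lr$. The integral in \eqref{ab} is bounded in the same way, by Proposition \ref{count}(ii) with $\delta/2$ in place of $\delta$.

If $z$ belongs to the set in \eqref{c}, the curve $X_t(z_a)$ has length at least $\rho$ inside the doubled ball $2B$. Thus
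\[
\rho\le|h|\int_0^1|DX_t(z_a)|\,\mathbf 1_{\{X_t(z_a)\in2B\}}\,da .
\]
Put $\cS'=\cS_\delta\cap\{\alpha\ge a_\ell/2\}$. Integrate in $z$, use \eqref{dual}, and change variables by $\Phi_t$. The measure in \eqref{c} is at most a constant times
\[
\frac{|h|}\rho\,|2B|\,\sup_y\int_{\{u:\,(y,u)\in\Phi_t\cS'\}}|\p_v\Phi_{-t}(y,u)|\,du .
\]
If $\ell\le\ell_*$, the supremum is $\lesssim R^m$ by Lemma \ref{short} and reversibility. In general it is $\lesssim R^{m-1}L$. To see this, use $\iota\Phi_t\cS_\delta=\cS_\delta$ and apply Proposition \ref{count}(ii) to the lines on which only one coordinate of $u$ varies.

This completes the proof for $m=3$. For $m=2$, let $\G$ consist of the points of $Z_R$ whose planar part lies in the set just constructed. The third components of $\Delta X$ and of the velocity difference are at most $(1+T)|h|$, so \eqref{ab} follows. If $\rho\le2(1+T)|h|$, then \eqref{c} follows from invariance of measure alone. Otherwise the planar part of $\Delta X$ exceeds $\rho/2$. We then use the planar bound, and the variables $(x_3,v_3)$ contribute a factor $O(\rho R)$. The statement for $\Phi_{-t}$ follows by reversibility.
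\end{proof}

The next lemma says that composition with $X_t$ costs no derivative below the order $\frac12$.

\begin{lemma}\label{comp}
Let $0<s<\frac12$. Let $g$ be a function on $\Om$ with values in a Hilbert space, such that
\[
\|g(\cdot+k)-g\|_{L^2}\le H(|k|+\delta)^s\quad\text{for all }k\in\R^3.
\]
Then
\[
\int_\G\|g(X_t(z+h))-g(X_t(z))\|^2dz\lesssim L_0R^3H^2r^{2s},
\]
and likewise for $X_{-t}$.
\end{lemma}
\begin{proof}
Let $\rho_j=2^jr$ for $j\ge0$. Only scales $\rho_j\lesssim1+\operatorname{diam}\Om$ will occur. For these, $B_j(y)=B(y,\rho_j)\cap\Om$ has volume $\approx\rho_j^3$ when $y\in\Om$. Let $g_j(y)$ be the mean of $g$ over $B_j(y)$, and put
\[
E(y)=\|g(y)-g_0(y)\|,\qquad G_j(y)^2=\rho_j^{-6}\iint_{B_{j+2}(y)\times B_{j+2}(y)}\|g(a)-g(b)\|^2da\,db .
\]
The hypothesis and Fubini's theorem give $\|E\|_{L^2}\lesssim Hr^s$ and $\|G_j\|_{L^2}\lesssim H\rho_j^s$.

Given $y,\bar y\in\Om$, compare successive means up to the first scale with $\rho_j\ge|y-\bar y|$. This gives
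\[
\|g(y)-g(\bar y)\|\lesssim E(y)+E(\bar y)+G_0(y)+\sum_{j\ge0}\mathbf 1_{\{|y-\bar y|>\rho_j\}}\big(G_j(y)+G_j(\bar y)\big).
\]
Take $y=X_t(z)$ and $\bar y=X_t(z+h)$. By invariance of measure, the first three terms have $L^2(\G)$ norm $\lesssim R^{3/2}Hr^s$.

For the $j$-th term, cover $\Om$ by balls $B$ of radius $\rho_j$, centred in $\Om$, with bounded overlap. We have $\sup_{B\cap\Om}G_j^2\lesssim\rho_j^{-3}\int_{B\cap\Om}G_{j+1}^2$. By \eqref{c}, the square of the $L^2(\G)$ norm of this term is at most a constant times
\[
L_0R^3\frac{|h|}{\rho_j}\|G_{j+1}\|_{L^2}^2\lesssim L_0R^3H^2r^{2s}\,2^{-(1-2s)j}.
\]
The square roots are summable because $s<\frac12$.
\end{proof}

\section{Sobolev regularity}
\begin{proof}[Proof of Theorem \ref{main}]
Fix $s<\frac12$ and $\delta<\delta_0$. Put
\[
c_1=\frac{(1-2s)\vartheta}8,\qquad \eps=\frac{c_1}{4T},\qquad w_t(v)=e^{\eps(2T-t)|v|^2}.
\]
Weights decreasing in time are used in the same way in \cite{GKTT17,KL24,AL23}. Define
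\[
\mathfrak H(t)=1+\sup_{|h|\le1}(|h|+\delta)^{-s}\big\|w_t(v)\big(F(t,z+h)-F(t,z)\big)\big\|_{L^2}.
\]
This is bounded on $[0,T]$, because $\delta>0$. The $L^2_v$-valued function $g_\tau(x)=w_\tau F(\tau,x,\cdot)$ satisfies the hypothesis of Lemma \ref{comp} with $H=C\mathfrak H(\tau)$. For shifts larger than $1$ this follows from the Gaussian bound.

\emph{Step 1: the pointwise inequality.} Fix $h$. Split the velocities into the ball $|v|\le2$ and the shells $R/2<|v|\le R$ for $R=4,8,\dots$. For $\sigma\in[0,T]$, call $z$ \emph{$\sigma$-good} if it belongs to the set $\G(\sigma,R,h,\delta)$ for the backward flow, where $R$ is the radius of its shell or ball. Put
\[
e_\sigma(z)=\begin{cases}\min\big(1,|\Phi_{-\sigma}(z+h)-\Phi_{-\sigma}(z)|\big)&\text{if $z$ is $\sigma$-good},\\1&\text{otherwise.}\end{cases}
\]

Subtract \eqref{mild} at $z$ and at $z+h$, and use $|e^{-a}-e^{-b}|\le|a-b|$ for $a,b\ge0$. Write $[\,\cdot\,]_\sigma$ for the absolute difference of the values at $\Phi_{-\sigma}z$ and $\Phi_{-\sigma}(z+h)$. Then
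\[
|F(t,z+h)-F(t,z)|\lesssim[F_0]_t+\int_0^t\Big([Q^+(F,F)(\tau)]_{t-\tau}+e^{-\vartheta|v|^2/2}[\nu(F)(\tau)]_{t-\tau}\Big)d\tau .
\]
The first term and the integrand are always $\lesssim e^{-\vartheta|v|^2/4}$. We use this bound at points which are not good.

At good points we change first the position and then the velocity in the integrand. The change of position is estimated by \eqref{Qx}. The change of velocity is estimated by interpolating \eqref{Qv} with the Gaussian bound, with exponents $2s$ and $1-2s$. The term $[F_0]_t$ is interpolated in the same way. Since $w_t/w_\tau=e^{-\eps(t-\tau)|v|^2}$, we obtain
\begin{equation}\label{pt}
\begin{split}
w_t|F(t,z+h)-F(t,z)|\lesssim{}&e^{-c_1|v|^2/2}\Big(e_t(z)^s+\int_0^te_\sigma(z)^s\,d\sigma\Big)\\
&+\int_0^te^{-\eps\sigma|v|^2}\,Y_\sigma(z)\,d\sigma,
\end{split}
\end{equation}
where
\[
Y_\sigma(z)=\mathbf 1_{\{z\text{ is $\sigma$-good}\}}\big\|g_{t-\sigma}(X_{-\sigma}(z+h))-g_{t-\sigma}(X_{-\sigma}(z))\big\|_{L^2_v}.
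\]

\emph{Step 2: summation over the speeds.} Let $b=\log\log(1/\delta)\ge1$. At time $\sigma$, \eqref{L} gives $\log L\lesssim R^{3/2}(\log R+b)$. If $2R\sigma>\ell_*$, it gives the better bound
\[
\log L\lesssim(R\sigma)^{3/2}(\log R+b)\lesssim\sigma R^{3/2}(\log R+b).
\]
By Young's inequality there is $\Lambda=Cb^4$ such that, in all cases,
\begin{equation}\label{LL}
L\le e^{c_1R^2/8+\Lambda},\qquad L_0\lesssim e^{\eps\sigma R^2/4+\Lambda\sigma}.
\end{equation}
By \eqref{ab}, the integral of $e_\sigma$ over a shell is at most $Lr$. H\"older's inequality and \eqref{LL} give
\[
\int e^{-c_1|v|^2}e_\sigma^{2s}\,dz\lesssim\sum_Re^{-c_1R^2/4}R^3(Lr)^{2s}\lesssim e^{\Lambda}r^{2s}.
\]
Lemma \ref{comp} and \eqref{LL} give
\begin{align*}
\int e^{-2\eps\sigma|v|^2}Y_\sigma^2\,dz&\lesssim\mathfrak H(t-\sigma)^2r^{2s}\sum_Re^{-\eps\sigma R^2/2}L_0R^3\\
&\lesssim\sigma^{-3/2}e^{\Lambda\sigma}\mathfrak H(t-\sigma)^2r^{2s}.
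\end{align*}

\emph{Step 3: conclusion.} Take the $L^2$ norm of \eqref{pt} and then the supremum over $h$. With $C$ independent of $\delta$,
\[
\mathfrak H(t)\le Ce^\Lambda+C\int_0^t(t-\tau)^{-3/4}e^{\Lambda(t-\tau)}\mathfrak H(\tau)\,d\tau .
\]
The Gronwall lemma with the integrable kernel $\sigma^{-3/4}$, applied to $e^{-\Lambda t}\mathfrak H(t)$, gives $\mathfrak H(t)\lesssim e^{(1+T)\Lambda}$. For $|h|<\delta_0$ choose $\delta=|h|$. Then
\[
\big\|e^{\eps T|v|^2}\big(F(t,z+h)-F(t,z)\big)\big\|_{L^2}\lesssim|h|^s\exp\Big(C\big(\log\log\tfrac1{|h|}\big)^4\Big).
\]
The last factor is smaller than any negative power of $|h|$, and $s<\frac12$ was arbitrary. This proves \eqref{est}; the case $|h|\ge\delta_0$ is trivial.

Finally, $F$ is bounded. For $p\ge2$ and any $\theta<1$ we therefore have $\|F(t,\cdot+h)-F(t)\|_{L^p}^p\lesssim|h|^\theta$. The Gagliardo seminorm of $W^{s,p}$ is finite when $sp<\theta$.
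\end{proof}

\section{Optimality and loss of regularity}\label{sec:neg}
\subsection{Reduction to the billiard flow}
In this subsection $\Om$ is any smooth bounded domain or periodic cylinder. Put
\[
\|F\|_*=\sup_{0\le t\le1}\|e^{(2-t)|v|^2}F(t)\|_\infty.
\]
By conservation of energy, the collision terms at time $\tau$ are bounded by $C\langle v\rangle e^{-(2-\tau)|v|^2}\|F\|_*^2$. Also $\int_0^t\langle v\rangle e^{-(t-\tau)|v|^2}d\tau\lesssim1$. So for small $\eps_0$, the right side of \eqref{mild} is a contraction on the nonnegative functions with $\|F\|_*\le2\eps_0$. Every $F_0\in\mathcal X_k$ has a solution on $[0,1]$, which depends continuously on $F_0$ in this norm.

Baire's theorem was used in a similar spirit for transport equations in \cite{GG}.

\begin{lemma}\label{baire}
Fix $t\in(0,1]$, $0<s<1$, $1\le p<\infty$ and $R_0>0$, and let $\mathcal O=\Om\times\{|v|<R_0\}$. Suppose that $F(t)\in W^{s,p}(\mathcal O)$ for a non-meagre set of $F_0\in\mathcal X_k$. Then there are a finite $k'\le k$ and constants $c,c',C>0$ with the following property.

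Let $\chi\in C_c^\infty(\mathcal O)$ satisfy $0\le\chi\le1$, and assume that the speeds in its support lie in an interval of length $c'$. Let $0<a\le c'/\|\chi\|_{C^{k'}}$. Then there is a function $W$ with $\|W\|_{W^{s,p}(\mathcal O)}\le C$ such that, almost everywhere,
\begin{equation}\label{W}
W\ge2ca\ \text{ on }\{\chi\circ\Phi_t=1\},\qquad W\le ca\ \text{ on }\{\chi\circ\Phi_t=0\}.
\end{equation}
\end{lemma}
\begin{proof}
The sets $\{F_0:\|F(t)\|_{W^{s,p}(\mathcal O)}\le n\}$ are closed, by Fatou's lemma. Hence one of them contains a neighbourhood of some $F_0$. For suitable $k'$ and $c'$, this neighbourhood contains $\tilde F_0=F_0+a\,\chi\circ\iota$. The difference $U=\tilde F-F$ of the two solutions satisfies $\|U(t)\|_{W^{s,p}(\mathcal O)}\le2n$ and
\[
\big(\p_t+v\cdot\nabla_x+\nu(\tilde F)\big)U=Q^+(U,\tilde F)+Q^+(F,U)-\nu(U)F .
\]
Integrate along trajectories to get $U=U_0+\mathcal AU$. Here $U_0$ is the transported and damped initial difference, and the linear operator $\mathcal A$ has norm $O(\eps_0)\le\frac12$ for $\|\cdot\|_*$. Since $\nu(\tilde F)$ is bounded for $|v|\le R_0$, there is $c=c(R_0)>0$ with
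\[
3ca\,\chi\circ\Phi_t\le U_0(t)\circ\iota\le a\,\chi\circ\Phi_t .
\]

The flow preserves speed. So at all times and positions, $U_0$ is supported in one set $\Sigma$ of velocities with $|\Sigma|\lesssim c'$. By \eqref{carl} and conservation of energy,
\[
\|\mathcal AU_0\|_*\lesssim a\Big(|\Sigma|+\sup_v\int_\Sigma\frac{du}{|u-v|}\Big)\lesssim a\,c'^{2/3}.
\]
Thus $|U-U_0|\le2\|\mathcal AU_0\|_*\le ca$ if $c'$ is small. Take $W=U(t)\circ\iota$.
\end{proof}

We will use the standard fact that, on a box, the $p$-th power of the $W^{s,p}$ norm controls the integral of the $p$-th powers of the one-dimensional seminorms in any coordinate direction.

\subsection{A row of discs}
\begin{proof}[Proof of Theorem \ref{sharp}]
Fix an integer $n>1+(3+kp)/(sp-1)$ and put $\sigma_j=(-1)^j$. From the disc of radius $10n+20$ about the origin, remove the unit discs with centres $(10j,\sigma_j)$, $1\le j\le n$. These touch the $x_1$-axis alternately from below and from above.

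We look for trajectories which hit the discs in turn, at the points
\[
P_j=\big(10j+\sin\psi_j,\ \sigma_j(1-\cos\psi_j)\big).
\]
Let $\sigma_{j+1}b_j$ be the angle with the axis after the $j$-th bounce, and $\sigma_1b_0$ the initial angle. The reflection law and the slopes of the flights give
\begin{equation}\label{row}
\psi_j=\frac{b_{j-1}-b_j}2\quad(1\le j\le n),\qquad \tan b_j=\frac{2-\cos\psi_j-\cos\psi_{j+1}}{10+\sin\psi_{j+1}-\sin\psi_j}\quad(1\le j<n).
\end{equation}
Let $\eps$ be small and prescribe $b_0,b_n\in[\eps/2,\eps]$. The right side of the second equation is nonnegative and vanishes to second order at the origin. So \eqref{row} is a contraction for $(b_1,\dots,b_{n-1})\in[0,\eps]^{n-1}$, and has a solution.

All the $b_j$ are positive. Indeed $b_j=0$ forces $\psi_j=0$, hence $b_{j-1}=0$, and eventually $b_0=0$. The $j$-th bounce has angle $(b_{j-1}+b_j)/2>0$ with the wall. We have therefore found a true trajectory with transversal bounces.

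Compare the two solutions with the same $b_0$ and with $b_n=\eps$ and $b_n=\eps/2$. The differences $\Delta_j$ of the $b_j$, in modulus, satisfy
\[
\Delta_0=0,\qquad \Delta_j\le C\eps(\Delta_{j-1}+\Delta_j+\Delta_{j+1}).
\]
By induction $\Delta_j\lesssim\eps\Delta_{j+1}$, so $\Delta_1\lesssim\eps^n$. The two incoming lines are parallel and $O(\eps^n)$ apart, while the outgoing directions differ by $\eps/2$.

Fix $t$ and put $r_0=(10n+10)/t$ and $R_0=r_0+1$. Start on either line at a point with $x_1\in(0,1)$, with planar speed in $[r_0,r_0+\eps]$ and with $|v_3|\le\eps$. At time $t$ the particle has passed the last disc and is at distance at least $1$ from the walls. We can therefore choose $\chi$ which equals $1$ near the end states with $b_n=\eps$ and $0$ near those with $b_n=\eps/2$. We can arrange that $\|\chi\|_{C^k}\lesssim\eps^{-k}$ and that the speeds in its support fill an interval of length $O(\eps)$.

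If the theorem fails for this $t$, Lemma \ref{baire} provides $W$ with $a\approx\eps^k$. The parameters $(x_1,x_3,v)$ considered above form a set of measure $\gtrsim\eps^3$. For almost all of them, \eqref{W} and continuity of the flow at regular points show that $x_2\mapsto W$ varies by at least $ca$ between two points $O(\eps^n)$ apart. The one-dimensional embedding $W^{s,p}\subset C^{0,s-1/p}$ gives
\[
1\gtrsim\|W\|_{W^{s,p}(\mathcal O)}^p\gtrsim\eps^3\,\eps^{kp}\,\eps^{-n(sp-1)}.
\]
This is false as $\eps\to0$.
\end{proof}

\subsection{A corrugated wall}
Near the wall constructed below, the billiard is close to a standard map with a large parameter. We find its orbits by the contraction argument of the anti-integrable limit \cite{AA}. The use of a sequence of shrinking scales is modelled on \cite{ACM}.

\begin{proof}[Proof of Theorem \ref{loss}]
\emph{Step 1: the domain.} Choose $\psi$ and $\zeta$ of Gevrey order $2$ as follows. The function $\psi$ is $1$-periodic and equals $X^2/2$ on $[-\frac14,\frac14]$. The function $\zeta$ is supported in $(-3,3)$ and equals $1$ on $[-2,2]$. Fix a large integer $K$, depending only on $\psi$. For each sufficiently large power $A$ of $2$, put
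\[
n=A^6,\qquad\lambda=A^{-8},\qquad\beta=e^{-A^5},\qquad\varphi(X)=\frac{X^2}2+A\psi(X),
\]
and
\[
f_A(x_1)=\beta\,\varphi(X)\,\zeta\Big(\frac X{KAn}\Big),\qquad X=\frac{x_1-100K/A}\lambda .
\]
The support of $f_A$ lies within $3K/A$ of $100K/A$, so these supports are disjoint. We have $|f_A^{(j)}|\le C^{j+1}(j!)^2A^{8j+C}e^{-A^5}$, and $\sup_AA^{8j+C}e^{-A^5}\le C^{j+1}(j!)^2$. Hence $\sum_Af_A$ is Gevrey.

Take a convex body in $\{x_2>0\}$ with Gevrey boundary, whose boundary contains the square $\{x_2=0,\ |x_1|,|x_3|\le3\}$. Replace this square by the graph $x_2=\zeta(x_3)\sum_Af_A(x_1)$. This defines $\Om$.

\emph{Step 2: many trajectories.} Fix $A$ and work in $|x_3|<2$, where the motion in $(x_1,x_2)$ decouples from $x_3$. In the coordinates $(X,x_2/\beta)$, the wall is the graph of $\varphi$ for $|X|\le2KAn$. True slopes are $\gamma=\beta/\lambda$ times the slopes in these coordinates.

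An \emph{itinerary} is a sequence of integers $0=k_0<k_1<\dots<k_n$ with
\[
KA\le k_{j+1}-k_j\le KA+A/2.
\]
We look for bounces at $X_j=k_j+u_j$ with $|u_j|\le\frac14$. For $K$ large, the chord between two consecutive points lies above the graph by at least
\begin{equation}\label{height}
\tfrac12(X-X_j)(X_{j+1}-X)-2A\|\psi'\|_\infty\,e\ \ge\ Ae,\qquad e=\min(X-X_j,X_{j+1}-X).
\end{equation}
So it is a possible flight, transversal at both ends. Its slope is
\begin{equation}\label{slope}
m_j=\frac{X_j+X_{j+1}}2+\frac{A(u_{j+1}^2-u_j^2)}{2(X_{j+1}-X_j)} .
\end{equation}
The reflection law is
\[
\arctan(\gamma m_{j-1})+\arctan(\gamma m_j)=2\arctan(\gamma\varphi'(X_j)),
\]
and $\varphi'(X_j)=X_j+Au_j$. Since $\gamma$ is smaller than any power of $1/A$, this law reads
\begin{equation}\label{std}
4Au_j=X_{j+1}-2X_j+X_{j-1}+\varrho_j(u_{j-1},u_j,u_{j+1}),\qquad 0<j<n,
\end{equation}
with $\|\varrho_j\|_{C^1}\lesssim1/K$. We take $K$ so large that this norm is at most $\frac1{10}$. The right side of \eqref{std} is then at most $A/2+2$ in modulus. For each itinerary and each $u_0,u_n\in[-\frac14,\frac14]$, the contraction principle gives a unique solution in $[-\frac14,\frac14]^{n-1}$.

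Compare two solutions with the same itinerary and the same $u_0$, and let $\Delta_j$ be the modulus of the difference of the $u_j$. By \eqref{std},
\[
2A\Delta_j\le\Delta_{j-1}+\Delta_{j+1},\qquad\Delta_{j+1}\le5A\Delta_j+2\Delta_{j-1}.
\]
Since $\Delta_0=0$, induction gives $A\Delta_j\le\Delta_{j+1}\le6A\Delta_j$ for $j\ge1$. Thus
\begin{equation}\label{exp}
A^{n-1}\Delta_1\le\Delta_n\le(6A)^{n-1}\Delta_1 .
\end{equation}

There are at least $(A/2)^n$ itineraries. Hence there is a family $\mathcal F$ of at least $(A/2)^n(2KAn)^{-4}$ of them which share the values of $k_1,k_{n-2},k_{n-1},k_n$. On this family, \eqref{std} determines $u_{n-1}$ up to $O(1/A)$. By \eqref{slope}, for $K$ and $A$ large there is a number $m_*$ with
\begin{equation}\label{mstar}
|m_{n-1}-m_*-u_n/2|\le\tfrac1{32}
\end{equation}
for all solutions with itinerary in $\mathcal F$.

\emph{Step 3: the test function.} Fix $t\in(0,1]$. For $|u_0|,|u_1|<\frac14$ and $\sigma\in(-1,1)^4$, define an initial state $z(u_0,u_1,\sigma)$ as follows. The position lies on the chord from $X_0$ to $X_1$, at $X=k_1/2+\sigma_1$, and $x_3=\sigma_3$. The planar velocity points along this chord towards $X_1$, with speed
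\[
\frac\lambda t\Big(k_{n-1}+\frac{KA}2-\frac{k_1}2+\sigma_2\Big),
\]
and $v_3=\lambda\sigma_4$. By \eqref{height}, the ends of the chord depend on its line in a Lipschitz way. So this parametrization and its inverse have Lipschitz constants at most $\beta^{-C}$.

Suppose the trajectory of $z$ is one of those of Step 2, with itinerary in $\mathcal F$. At time $t$ it is then on the last chord, at $X=k_{n-1}+KA/2+O(1)$. By \eqref{height} it is at distance at least $\beta$ from the wall.

Let $E_+$ and $E_-$ be the sets of these end states with $u_n\in[\frac18,\frac14]$ and $u_n\in[-\frac14,-\frac18]$, respectively. By \eqref{mstar}, the values of $v_2/v_1$ on the two sets differ by at least $\gamma/16$. Since $v_1\ge\lambda$, the sets are at distance $\gtrsim\beta$ from each other. Mollifying the indicator of a neighbourhood of $E_+$, we obtain $\chi\in C_c^\infty(\Om\times\R^3)$ with $0\le\chi\le1$ and
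\[
\chi=1\text{ on }E_+,\qquad\chi=0\text{ on }E_-,\qquad\|\chi\|_{C^j}\lesssim_j\beta^{-j}.
\]
The speeds in its support are $O(1/(At))$, which tends to $0$.

\emph{Step 4: conclusion.} Fix $0<s<1$. Suppose that $F(t)\in W^{s,1}(\Om\times\{|v|<1\})$ for a non-meagre set of $F_0\in\mathcal X_\infty$. For large $A$, Lemma \ref{baire} provides $W$ with $a\approx\beta^{k'}$. The function $\widetilde W(u_0,u_1,\sigma)=W(z(u_0,u_1,\sigma))$ has $W^{s,1}$ norm at most $\beta^{-C}$ on the box of parameters.

Fix $u_0$, $\sigma$ and an itinerary in $\mathcal F$. By \eqref{exp}, the two ranges of $u_n$ in Step 3 correspond to two intervals $I_\pm$ of values of $u_1$. Each has length at least $(6A)^{-n}/8$, and both lie in one interval of length $A^{1-n}$. Different itineraries give disjoint intervals, because $(u_0,u_1)$ determines the planar trajectory. By \eqref{W}, for almost every $(u_0,\sigma)$,
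\[
\iint\frac{|\widetilde W(u_0,u,\sigma)-\widetilde W(u_0,u',\sigma)|}{|u-u'|^{1+s}}\,du\,du'\gtrsim a\,|\mathcal F|\,(6A)^{-2n}A^{(n-1)(1+s)}.
\]
The right side is $\gtrsim aA^{-C}(A^s/72)^n$. Integrating in $(u_0,\sigma)$, we find
\[
(A^s/72)^{A^6}\lesssim\beta^{-C}=e^{CA^5},
\]
with $C$ independent of $A$. This is false for large $A$.

So for generic $F_0$, the function $F(t)$ lies in none of the spaces $W^{1/j,1}(\Om\times\{|v|<1\})$, $j\ge2$. On this bounded set, every $W^{s,p}$ with $s>0$ is contained in one of them.
\end{proof}

\end{document}
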